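\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\hP}{\widehat{\mathbf{P}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bY}{\overline{Y}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Fluctuation exponents for directed polymers in a Gaussian environment in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a Gaussian random walk on $\R^d$ in a stationary Gaussian environment which is independent in time. If the environment has finite range, we prove that the fluctuation and wandering exponents satisfy $\chi\le 1/3$ and $\xi\le 2/3$, in every dimension and at every temperature. For a class of environments whose covariance decays like $|x|^{-\theta}$, we determine the exponents exactly: $\chi=(2-\theta)/(4+\theta)$ and $\xi=3/(4+\theta)$, with bounds that match up to constants. This holds at every temperature when $\theta<\theta_d$, where $\theta_d>0$ for all $d$ and $\theta_d\to2$ as $d\to\infty$.
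\end{abstract}

\section{Introduction}

A directed polymer is a Markov chain whose law is reweighted by a random space-time field. Carmona, Guerra, Hu and Mejane \cite{CGHM} showed that an exponentially recurrent chain in an infinitely divisible environment is in strong disorder at every temperature. For random walks on $\Z^d$, much is now known about when strong disorder holds (see \cite{JL} and the references there). Much less is known about the size of the fluctuations in that phase. We study this question for the model of Petermann \cite{Pet} and Mejane \cite{Mej}:
\begin{itemize}
\item The chain $(S_i)_{i\ge0}$ is a random walk on $\R^d$ with standard Gaussian steps, started at $0$. Its expectation is written $\mathbb E$.
\item The environment is a sequence $(g(i,\cdot))_{i\ge1}$ of independent, centered, stationary Gaussian fields on $\R^d$, called \emph{layers}. They have a common smooth covariance $\Gamma(x-y)=\E[g(i,x)g(i,y)]$.
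\item The energy of a path is $H_n(S)=\sum_{i=1}^n g(i,S_i)$.
\item At inverse temperature $\beta>0$, the normalized partition function, the Gibbs measure and the free energy are
\[
Z_n=\mathbb E\, e^{\beta H_n-n\beta^2\Gamma(0)/2},\qquad
\av f=\frac{\mathbb E\,[f e^{\beta H_n}]}{\mathbb E\, e^{\beta H_n}},\qquad
p_n(\beta)=\frac1n\E\log Z_n .
\]
By superadditivity, $p_n(\beta)$ converges to $p(\beta)=\sup_n p_n(\beta)$.
\end{itemize}

One expects $\log Z_n$ to fluctuate by $n^\chi$ and the path to wander a distance $n^\xi$. The following is known about these exponents.
\begin{itemize}
\item Gaussian concentration gives $\chi\le1/2$. Mejane \cite{Mej} proved $\xi\le3/4$ in all dimensions, and Petermann \cite{Pet} proved $\xi\ge3/5$ for $d=1$. For lattice polymers, the method of \cite{BKS} gains a logarithm in the variance \cite{AZ}. For the related model of rotationally invariant first passage percolation, the bound $\chi\le 1/2-\eps$ for some $\eps>0$ was proved recently by Basu, Sidoravicius and Sly \cite{BSS} and by Armstrong and Bou-Rabee \cite{AB}.
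\item For solvable models in $d=1$ one has $\chi=1/3$ and $\xi=2/3$ \cite{BQS,Sep}. For $d\ge2$ no solvable model is available.
\item If $\Gamma(x)\asymp|x|^{-\theta}$ with $\theta$ not too large, the prediction \cite{MHKZ,MP} is that the exponents take the Flory values
\begin{equation}\label{flory}
\chi_\theta=\frac{2-\theta}{4+\theta},\qquad \xi_\theta=\frac{3}{4+\theta}.
\end{equation}
For the continuous time model, Lacoin \cite{Lac} proved $\xi_\theta\le\xi\le3/4$ when $\theta<\min(d,2)$. He also showed that for $d\ge3$ and $\theta>2$ there is a weak disorder phase. Ben Arous and Kivimae \cite{BK} study wandering exponents in the limit of infinite dimension.
\end{itemize}

We consider two kinds of covariance. The short range assumption is
\begin{equation}\tag{SR}\label{SR}
\Gamma\text{ has compact support.}
\end{equation}
The long range assumption, with parameter $\theta>0$, is that for some $c,C>0$ and every $R\ge1$,
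\begin{equation}\tag{LR}\label{LR}
\Gamma(x)\ge c(1+|x|)^{-\theta},\qquad \Gamma=\Gamma_R^<+\Gamma_R^>,\qquad \Gamma_R^>(0)\le CR^{-\theta},
\end{equation}
where $\Gamma_R^<$ and $\Gamma_R^>$ are smooth covariances, $\Gamma_R^<\ge0$, and $\Gamma_R^<(x)=0$ for $|x|\ge R$. For example, take $\Gamma(x)=\int_1^\infty\Gamma_0(x/u)u^{-1-\theta}du$, where $\Gamma_0\not\equiv0$ is a smooth nonnegative radial covariance supported in the unit ball. This $\Gamma$ is a constant multiple of $|x|^{-\theta}$ for $|x|\ge1$.

We prove two theorems.

\begin{theorem}\label{T1}
Assume \eqref{SR}, and let $d\ge1$, $\beta>0$, $q\ge1$ and $\eps>0$. There is $C<\infty$ such that for all $n\ge2$,
\begin{itemize}
\item[(a)] $\big(\E|\log Z_n-\E\log Z_n|^q\big)^{1/q}\le n^{1/3}e^{C\sqrt{\log n}}$;
\item[(b)] $\big(\E\av{\max_{i\le n}|S_i|^q}\big)^{1/q}\le n^{2/3}e^{C\sqrt{\log n}}$;
\item[(c)] $0\le p(\beta)-p_n(\beta)\le Cn^{-2/3+\eps}$.
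\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
There are numbers $\theta_d\le\min(d,2)$, with $\inf_d\theta_d>0$ and $\lim_{d\to\infty}\theta_d=2$, such that the following holds. Assume \eqref{LR} with $\theta<\theta_d$, and let $\beta>0$. Then, as $n\to\infty$,
\begin{itemize}
\item[(a)] $\Var(\log Z_n)\asymp n^{2\chi_\theta}$;
\item[(b)] $\E|\av{S_n}|^2\asymp\E\av{\max_{i\le n}|S_i|^2}\asymp n^{2\xi_\theta}$.
\end{itemize}
\end{theorem}

Theorem \ref{T1} says that the one-dimensional KPZ values bound the exponents in every dimension. For $d\ge2$ the true exponents are believed to be strictly smaller, and we do not prove this. In Theorem \ref{T2} we do not find the best value of $\theta_d$, which should be $1/2$ for $d=1$. Both proofs use the invariance of the model under shears, so they do not apply as they stand to lattice walks.

Theorem \ref{T1} comes from an exact formula. The gradient of the spatial covariance of $\log Z_n$ equals the mean of $\beta^2\sum_i\nabla\Gamma(S_i-S_i')$ for two polymers $S,S'$ in the same environment. Since $\nabla\Gamma$ is odd, this sum stops contributing once the two polymers become exchangeable, and each close encounter gives them a chance to do so. Thus the variance is at most the wandering distance, up to a factor $n^{o(1)}$, which gives $2\chi\le\xi$. The classical inequality $2\xi\le1+\chi$ (see \cite{NP,Mej}) then concludes. The closest earlier idea that we know is due to Gu and Quastel \cite{GQ}. They combine integration by parts with a cancellation between two polymers to show that white noise is invariant for the one-dimensional stochastic Burgers equation.

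For Theorem \ref{T2} we show that a polymer which fluctuated more than $n^{\chi_\theta}$ could be bent away from itself at a negligible cost. This contradicts an interpolation inequality for two coupled replicas, in the spirit of Kahane \cite{Kah} and of Guerra and Toninelli \cite{GT}. Averaging over small displacements is the idea of \cite{BKS}, and \cite{AB} also uses it within an induction on scales.

The plan is as follows:
\begin{itemize}
\item Section 2 derives exponential moments and displacement bounds from bounds on the fluctuations of $\log Z_n$.
\item Section 3 gives the two consequences of Gaussian integration by parts that we need.
\item Sections 4 and 5 prove Theorems \ref{T1} and \ref{T2}.
\end{itemize}
From here on we take $\beta=1$, which amounts to replacing $\Gamma$ by $\beta^2\Gamma$. A constant is \emph{absolute} if it does not depend on $d$, $\Gamma$ or $n$.

\section{Exponential moments and displacement}

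For a probability measure $P$ on paths $(S_0,\dots,S_n)$, put
\[
Y=\log\int e^{H_n}dP,\qquad \bY=Y-\E Y,
\]
and let $\av\cdot$ be the corresponding Gibbs measure. We write $\hP(A)=\E\av{\ind_A}$, and $\|\cdot\|_q$ for the norm of $L^q(\hP)$.

We call $P$ a \emph{bridge mixture} if, given $(S_0,S_n)$, the path is the Gaussian random walk bridge between these points. The law of $(S_0,S_n)$ is arbitrary, so the free walk is an example. Define
\[
V(n)=\sup\{\Var Y:\ P\text{ is a bridge mixture of length }n\},\qquad
\sigma(n)=1+\max_{m\le n}\sqrt{V(m)} .
\]
By a division into $J$ \emph{blocks} we mean the intervals $(t_{j-1},t_j]$, where $t_j=\lfloor jn/J\rfloor$. The next result shows that a variance bound for all bridge mixtures implies exponential concentration.

\begin{proposition}\label{Pexp}
Assume \eqref{SR} or \eqref{LR}. There are absolute constants $c_0\in(0,1)$ and $C_0$ such that, for every bridge mixture of length $n$ and every $J\le n$, with $r=\lceil n/J\rceil$,
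\[
\E e^{k\bY}\le\exp\big(C_0Jk^2\sigma(r)^2\big)\qquad\text{whenever }|k|\le c_0/\sigma(r).
\]
\end{proposition}

We first collect five standard facts.
\begin{itemize}
\item[(F1)] Suppose that $g$ is the sum of two independent Gaussian fields, and that the energy of each path in the first has variance at most $v$. Then, conditionally on the second, $Y$ is subgaussian with variance parameter $v$. In particular $V(n)\le n\Gamma(0)$.
\item[(F2)] Let $P$ be a bridge mixture, and condition on the layers outside a block. By the Markov property, $Y$ is then a constant plus the log-partition function of a bridge mixture on that block.
\item[(F3)] Since $\Gamma$ vanishes at infinity, the environment is mixing under spatial translations.
\item[(F4)] The variable $Y$ is a convex function of $g$. By Ehrhard's inequality \cite{Ehr}, the Gaussian quantile of $\PP(Y\le y)$ is a concave function of $y$. Equivalently, $Y$ has the law of $\psi(G)$, where $G$ is standard Gaussian and $\psi$ is convex and nondecreasing (see also \cite{PV}).
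\item[(F5)] For a deterministic path $\gamma$, the field $g^\gamma(i,x)=g(i,x+\gamma_i)$ has the same law as $g$. Let $Y^\gamma$ and $\av\cdot^\gamma$ denote $Y$ and $\av\cdot$ computed in $g^\gamma$. Then $Y^\gamma$ is also the log-partition function, in $g$, of the \emph{shifted} path $S+\gamma$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{Pexp}]
Take first $J=1$ and write $\sigma=\sigma(n)$. Let $Y_1,Y_2,\dots$ be independent copies of $Y$, and put $L_j=\log\sum_{l\le2^j}e^{Y_l}$. An average of $2^j$ translates of $P$ is a bridge mixture. Sending the translates far apart and using (F3), we get $\Var L_j\le V(n)$.

In law, $L_{j+1}=\log(e^{L_j}+e^{L_j'})$ with $L'_j$ an independent copy of $L_j$. Hence
\[
\E L_{j+1}\le\E L_j+\log2+\tfrac12\E|L_j-L_j'|\le\E L_j+\sigma .
\]
Chebyshev's inequality gives $\PP(\max_{l\le 2^j}Y_l>\E Y+(j+2)\sigma)\le1/4$. Therefore $\PP(\bY>(j+2)\sigma)\le2^{-j}$.

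For the lower tail we use (F4). By Chebyshev's inequality, $\psi(0)$ and $\psi(1)$ are within $C\sigma$ of $\E Y$. By convexity, $\psi(-u)\ge\E Y-C\sigma(1+u)$ for $u\ge0$. So the centered variable $\bY/\sigma$ has exponential tails with absolute constants, and the case $J=1$ follows.

For general $J$, reveal the blocks one at a time. The $j$-th martingale increment of $Y$ is a conditional expectation of $Y-\E[Y\mid\text{layers outside block }j]$. Its conditional Laplace transform is therefore at most $\exp(C_0k^2\sigma(r)^2)$, by (F2), Jensen's inequality and the case $J=1$.
\end{proof}

We turn to the displacement. Put
\[
[\gamma,S]=\sum_{i=1}^n(\gamma_i-\gamma_{i-1})\cdot(S_i-S_{i-1}),\qquad |\gamma|_*^2=[\gamma,\gamma].
\]
We treat two cases together.
\begin{itemize}
\item For the free walk, we call $\gamma$ \emph{allowed} if $\gamma_0=0$, and we set $B=S$.
\item For a general bridge mixture, we call $\gamma$ \emph{allowed} if $\gamma_0=\gamma_n=0$. We let $B_i=S_i-S_0-\frac in(S_n-S_0)$ be the deviation of the path from its chord.
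\end{itemize}
For allowed $\gamma$, the law of $S+\gamma$ has density $\exp([\gamma,S]-|\gamma|_*^2/2)$ with respect to $P$. Thus
\begin{equation}\label{CM}
\av{e^{[\gamma,S]}}=\exp\big(\tfrac12|\gamma|_*^2+Y^\gamma-Y\big).
\end{equation}
If $|\gamma|_*=1$ and $u>0$, Markov's inequality and \eqref{CM} for $u\gamma$ give
\begin{equation}\label{tail}
\hP([\gamma,S]>u)\le e^{-u^2/4}+\PP\big(Y^{u\gamma}-Y>u^2/4\big).
\end{equation}

\begin{lemma}\label{Ldisp}
Let $2<q<2p$ and suppose that $1+\|\bY\|_p\le s$. There is $C=C(p,q)$ such that, for every allowed $\gamma$ and every unit vector $e$,
\begin{itemize}
\item[(i)] $\|Y^\gamma-Y\|_2\le C(|\gamma|_*\sqrt s+|\gamma|_*^2)$;
\item[(ii)] $\displaystyle\Big\|\max_{i<j}\frac{|(B_j-B_i)\cdot e|}{((j-i)/n)^{a}}\Big\|_q\le C\sqrt{ns}$, where $a=\frac14-\frac1{2q}$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $Y^{u\gamma}$ has the law of $Y$, the right side of \eqref{tail} is at most $e^{-u^2/4}+(8s/u^2)^p$. Hence $\|[\gamma,S]\|_q\le C|\gamma|_*\sqrt s$.

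By \eqref{CM} and Jensen's inequality,
\begin{equation}\label{jensen}
Y^\gamma-Y\ge\av{[\gamma,S]}-\tfrac12|\gamma|_*^2 .
\end{equation}
The same inequality for $g^\gamma$ and $-\gamma$ bounds $Y^\gamma-Y$ from above. This proves (i).

Finally, $(B_j-B_i)\cdot e=[\gamma,S]$ for an allowed $\gamma$ with $|\gamma|_*^2\le j-i$. So (ii) follows from Kolmogorov's continuity criterion.
\end{proof}

\begin{lemma}\label{Lstep}
For the free walk and every $M>0$, there is $C$ such that for $n\ge2$ and $0\le i<n$,
\[
\hP\big(|S_{i+1}-S_i|>C\sqrt{\log n}\big)\le n^{-M}.
\]
\end{lemma}

\begin{proof}
Suppose that $\gamma$ is allowed and is nonzero at no more than $r$ times. Given the layers at all other times, $Y^{u\gamma}$ and $Y$ have the same law. By (F1) and \eqref{tail},
\[
\hP([\gamma,S]>u|\gamma|_*)\le e^{-u^2/4}+2e^{-cu^4/r}.
\]
For $u=Cr^{1/4}\sqrt{\log n}$ with $C$ large, this is below any given negative power of $n$.

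Choose nested integer intervals $\{i+1\}=I_0\subset\dots\subset I_m=\{1,\dots,n\}$ with $|I_j|=\min(2^j,n)$. Fix a unit vector $e$, and let $v_j$ be the average of $(S_l-S_{l-1})\cdot e$ over $l\in I_j$. Then $v_j-v_{j+1}=[\gamma,S]$ for some $\gamma$ which vanishes outside $I_{j+1}$ and has $|\gamma|_*^2\le2^{-j}$. Also $v_m=[\gamma,S]$ for some $\gamma$ with $|\gamma|_*^2=1/n$. So, outside an event of probability $n^{-M}/d$,
\[
|v_0|\le C\sqrt{\log n}\sum_{j\ge0}2^{-j/4}.
\]
Apply this to each coordinate.
\end{proof}

\section{Integration by parts for two replicas}

In this section we first take the free walk and assume \eqref{SR}. Let $P_x$ be the law of the walk started at $x$, and let $Y(x)$ and $\av\cdot_x$ be its log-partition function and Gibbs measure. Under $\av\cdot_{x,y}=\av\cdot_x\otimes\av\cdot_y$ the two paths are called $S$ and $S'$. Define
\[
\Phi_x=\sum_{i=1}^n\av{\partial_1\Gamma(S_i-S_i')}_{x,0}.
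\]

\begin{proposition}\label{Pibp}
For every polynomial $f$,
\[
\frac{\partial}{\partial x_1}\E\big[f(Y(x))f(Y(0))\big]=\E\big[f'(Y(x))f'(Y(0))\,\Phi_x\big].
\]
\end{proposition}

\begin{proof}
Moving the starting point translates the whole path, so
\[
\partial_1Y(x)=\sum_{i=1}^n\int\partial_1g(i,S_i)\,e^{H_n(S)-Y(x)}P_x(dS).
\]
Fix $i$ and $S$. The Gaussian variable $\partial_1g(i,S_i)$ has covariance $\partial_1\Gamma(S_i-S_i')$ with $H_n(S')$. We integrate it by parts against $f'(Y(x))f(Y(0))e^{H_n(S)-Y(x)}$. By (F1), all the factors have moments of every order. The left side of the proposition then equals the right side plus
\[
\sum_{i=1}^n\E\Big[f(Y(0))\Big(f'(Y(x))\,\partial_1\Gamma(0)+(f''-f')(Y(x))\,\av{\partial_1\Gamma(S_i-S_i')}_{x,x}\Big)\Big].
\]
The function $\partial_1\Gamma$ is odd, and $S,S'$ are exchangeable under $\av\cdot_{x,x}$. So this sum is zero.
\end{proof}

The sum $\Phi_x$ has $n$ terms, but it is much smaller than $n$. Let $R$ be such that $\Gamma$ is supported in the ball of radius $R$. Let $\pi_x$ be the $\av\cdot_{x,0}$-probability that $|S_i-S_i'|\le R$ for some $1\le i\le n$.

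\begin{proposition}\label{Pforce}
For every $M>0$ there is $C$ such that, for all $n\ge2$ and all $x$,
\[
|\Phi_x|\le e^{C\sqrt{\log n}}\,\pi_x+b_x,\qquad\text{where }0\le b_x\le Cn\text{ and }\E b_x\le Cn^{-M}.
\]
\end{proposition}

\begin{proof}
Fix the environment. Then $S$ and $S'$ are independent Markov chains with the same transition kernels
\[
K_i(z,dy)=\frac{e^{z\cdot y}m_i(dy)}{\int e^{z\cdot y'}m_i(dy')},\qquad 0\le i<n.
\]
Here $m_i(dy)$ is $e^{-|y|^2/2+g(i+1,y)}dy$ multiplied by the partition function from $(i+1,y)$ to time $n$. It does not depend on $z$.

Let $\varrho=C\sqrt{\log n}$ be given by Lemma \ref{Lstep} with $M+1$ in place of $M$. Call $z$ \emph{slow} at time $i$ if $K_i(z,\{y:|y-z|\le\varrho\})\ge1/2$.

Suppose that $z$ and $z'$ are slow and that $|z-z'|\le R$. The density of $K_i(z',\cdot)$ with respect to $K_i(z,\cdot)$ has the form $a\,e^{(z'-z)\cdot(y-z)}$. Both measures give mass at least $1/2$ to the ball $|y-z|\le\varrho+R$, so $a\ge\frac12e^{-R(\varrho+R)}$. Therefore $K_i(z,\cdot)\wedge K_i(z',\cdot)$ has mass at least
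\[
\delta=\tfrac14e^{-2R(\varrho+R)}.
\]
Let $\kappa$ be this minimum, normalized to be a probability measure. Then
\begin{equation}\label{minor}
K_i(z,\cdot)\otimes K_i(z',\cdot)\ge\delta^2\,\kappa\otimes\kappa .
\end{equation}

Call $i\in\{1,\dots,n-1\}$ a \emph{trial} if $|S_i-S_i'|\le R$ and both points are slow. By \eqref{minor}, we can construct the pair $(S,S')$ by the usual splitting of a Markov kernel. At each trial we toss a coin with success probability $\delta^2$. On success, $(S_{i+1},S'_{i+1})$ is drawn from $\kappa\otimes\kappa$, and otherwise from the normalized remainder.

Let $\tau$ be the first successful trial, with $\tau=\infty$ if there is none. Given $\tau$ and the history up to $\tau$, the two paths after time $\tau$ are exchangeable. Since $\partial_1\Gamma$ is odd, the times $i>\tau$ contribute zero to $\Phi_x$.

It remains to count the times $i\le\min(\tau,n)$ at which $|S_i-S_i'|\le R$. They are of three kinds.
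\begin{itemize}
\item The trials up to $\tau$. Their expected number is $\delta^{-2}$ times the probability that $\tau<\infty$, and so is at most $\delta^{-2}\pi_x$.
\item The time $n$, which contributes at most $\pi_x$.
\item The times at which one of the two points is not slow. Their expected number is at most
\[
2\sum_{i<n}\Big(\av{\ind_{|S_{i+1}-S_i|>\varrho}}_x+\av{\ind_{|S_{i+1}-S_i|>\varrho}}_0\Big).
\]
\end{itemize}
Let $b_x$ be $\|\partial_1\Gamma\|_\infty$ times this last expression, and apply Lemma \ref{Lstep}.
\end{proof}

We now assume \eqref{LR}. The next result says that two polymers which stay apart have almost no positive correlation. Let $Y$ and $Y'$ be the log-partition functions, in the same environment, of two bridge mixtures of length $n$, each possibly shifted as in (F5). Let $\av\cdot_2$ be the product of their Gibbs measures. For $R\ge1$ and $I\subset\{1,\dots,n\}$, put
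\[
D_I=\{|S_i-S_i'|\ge R\text{ for all }i\in\{1,\dots,n\}\setminus I\},\qquad v=n\Gamma_R^>(0).
\]

\begin{proposition}\label{Ptwo}
The following hold with absolute constants $C$.
\begin{itemize}
\item[(i)] Let $I$ be a union of at most four blocks of length at most $r$, and let $0<k\le c_0/(2\sigma(r))$. Then
\[
\E\big[e^{k(Y+Y')}\av{\ind_{D_I}}_2^k\big]\le e^{Ck^2(v+\sigma(r)^2)}\,\E e^{kY}\,\E e^{kY'}.
\]
If $I$ is empty, this holds for all $k\in(0,1]$ and without the term $\sigma(r)^2$.
\item[(ii)] If $q=1-\E\av{\ind_{D_\emptyset}}_2$, then $\Cov(Y,Y')\le C\sigma(n)^2q^{1/6}+Cv$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Write $g=g^<+g^>$, where the two fields are independent with covariances $\Gamma_R^<$ and $\Gamma_R^>$. Let $\mathcal G$ be generated by $g$ on $I$ and by $g^>$ outside $I$. Put $h(S)=\sum_{i\notin I}g^<(i,S_i)$, and let $\tilde h$ be an independent copy of $h$. We compare two Gaussian fields indexed by $D_I$:
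\[
X_1(S,S')=h(S)+h(S'),\qquad X_0(S,S')=h(S)+\tilde h(S').
\]
Their variances agree, because $\Gamma_R^<(S_i-S_i')=0$ on $D_I$ for $i\notin I$. Their covariances satisfy $\mathcal C_1\ge\mathcal C_0$, because $\Gamma_R^<\ge0$.

For a finite nonzero measure $m$ on $D_I$, let $W_t=\int\exp(\sqrt t X_1+\sqrt{1-t}X_0)\,dm$. Integration by parts gives
\[
\frac d{dt}\E W_t^k=\frac{k(k-1)}2\,\E\big[W_t^k\av{\mathcal C_1-\mathcal C_0}_t\big]\le0,
\]
where $\av\cdot_t$ averages over two independent samples from the Gibbs measure of $W_t$. We use this conditionally on $\mathcal G$, and drop the constraint $D_I$ at $t=0$. This yields
\[
\E\big[e^{k(Y+Y')}\av{\ind_{D_I}}_2^k\big]\le\E\Big[\E[e^{kY}|\mathcal G]\;\E[e^{kY'}|\mathcal G]\Big].
\]

Now fix $g^<$ outside $I$, and let $\E'$ integrate over the variables that generate $\mathcal G$. We integrate first over the blocks of $I$, as in Proposition \ref{Pexp}, and then over $g^>$, by (F1). We obtain
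\[
(\E'e^{2kY})^{1/2}\le e^{Ck^2(v+\sigma(r)^2)}e^{k\E'Y}\le e^{Ck^2(v+\sigma(r)^2)}\,\E'e^{kY}.
\]
By Minkowski's inequality, $\|\E[e^{kY}|\mathcal G]\|_2\le e^{Ck^2(v+\sigma(r)^2)}\E e^{kY}$. The same holds for $Y'$, and the Cauchy--Schwarz inequality gives (i).

(ii) We may assume that $v\le\sigma(n)^2$ and that $Y,Y'$ are centered. Let $k=\eta/\sigma(n)$, where $\eta>0$ is below a small absolute constant. By Proposition \ref{Pexp} and Taylor's formula,
\[
\E e^{k(Y+Y')}-\E e^{kY}\E e^{kY'}=k^2\Cov(Y,Y')+O(\eta^3).
\]
Since $k\le1$, we have $1-\av{\ind_{D_\emptyset}}_2^k\le1-\av{\ind_{D_\emptyset}}_2$. So by (i) and the Cauchy--Schwarz inequality, the left side is at most $Ck^2v+C\sqrt q$. Hence
\[
\Cov(Y,Y')\le Cv+C\sigma(n)^2(\eta+\eta^{-2}\sqrt q),
\]
and we optimize over $\eta$.
\end{proof}

\section{Short range: Proof of Theorem \ref{T1}}

Write $\sigma_p=1+\|\bY\|_p$, $S^*=\max_{i\le n}|S_i|$ and $K=e^{C\sqrt{\log n}}$, where $C$ may change from line to line.

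Fix an integer $m\ge1$. Apply Proposition \ref{Pibp} to $f(y)=(y-\E Y)^m$, and integrate along the half-line $x=se_1$, $s\ge0$. By (F3) and H\"older's inequality,
\begin{equation}\label{varm}
\E\bY^{2m}-(\E\bY^m)^2\le m^2\sigma_{2m}^{2m-2}\int_0^\infty\|\Phi_{se_1}\|_m\,ds .
\end{equation}

Put $\ell=R+\|S^*\|_{3m}$. Lemma \ref{Ldisp}(ii) gives $\ell\le C\sqrt{n\sigma_{2m}}$, and then (F1) gives $\ell\le Cn^{3/4}$. Two paths started at distance $s$ can come within distance $R$ only if one of them moves by at least $(s-R)/2$. Therefore
\[
\|\pi_{se_1}\|_m\le(\E\pi_{se_1})^{1/m}\le C\min(1,(\ell/s)^3).
\]
For $s\le n^2$ we use Proposition \ref{Pforce}, with $M$ so large that $\|b_x\|_m\le Cn^{-2}$. For $s>n^2$ we use the trivial bound $|\Phi_x|\le Cn\pi_x$. The integral in \eqref{varm} is then at most $K\ell$, and so
\[
\E\bY^{2m}\le(\E\bY^m)^2+K\sqrt n\,\sigma_{2m}^{2m-3/2}.
\]
For $m=1$ the first term vanishes, and we get $\sigma_2\le Kn^{1/3}$. For $m\ge2$ we get $\sigma_{2m}\le C\sigma_m+Kn^{1/3}$. Induction over $m=2,4,8,\dots$ proves (a). Part (b) follows from (a) and Lemma \ref{Ldisp}(ii).

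For (c), let $Y'(x)$ be the log-partition function from $(n,x)$ to time $2n$. Then
\[
2n(p_{2n}-p_n)=\E\log\av{e^{\bY'(S_n)}}.
\]
The function $Y'(x)+|x|^2/2$ is convex. So on each unit cube, $Y'$ exceeds its maximum over the vertices by at most $d/8$. It follows that
\[
\bY'(x)\le W+\frac{|x|_1}n+2d,\qquad\text{where }W=\max_{z\in\Z^d}\Big(\bY'(z)-\frac{|z|_1}n\Big)_+ .
\]
Bounding the maximum by a sum gives $\E W^q\le Cn^d\sigma_{q+d}^{q+d}$. By (a) with $q$ large, $\E W\le Cn^{1/3+\eps}$.

Next, $e^{|S_n|_1/n}$ is at most a sum of $2^d$ terms $e^{[\gamma,S]}$ with $|\gamma|_*^2=d/n$. So \eqref{CM} gives $\E\log\av{e^{|S_n|_1/n}}\le C\sigma_2$. Thus $p_{2n}-p_n\le Cn^{-2/3+\eps}$. We may take $\eps<2/3$, and summing over $n,2n,4n,\dots$ proves (c). \qed

\section{Long range: Proof of Theorem \ref{T2}}

Assume \eqref{LR} with $\theta<\min(d,2)$, and write $\chi=\chi_\theta$ and $\xi=\xi_\theta$. By \eqref{flory},
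\[
2\xi=1+\chi,\qquad 2\chi=1-\theta\xi .
\]
The main step is the following upper bound.

\begin{proposition}\label{Pup}
We have $\sup_n\sigma(n)/n^{\chi}<\infty$ in each of the following cases:
\begin{itemize}
\item[(i)] $\theta<\theta_*$, where $\theta_*>0$ is an absolute constant;
\item[(ii)] $\chi\ge\chi_0$ and $d\ge d_0(\chi_0)$, where $\chi_0>0$ is arbitrary.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that the supremum is infinite. Let $n\to\infty$ along the times at which $\sigma(n)/n^\chi$ exceeds all its earlier values. Write $\sigma=\sigma(n)$ and $w=\sqrt{n\sigma}$. Then
\begin{equation}\label{record}
\sigma(m)\le(m/n)^\chi\sigma\quad\text{for }m\le n,\qquad \sigma/n^\chi\to\infty .
\end{equation}
In particular $\sigma=1+\sqrt{V(n)}$, so we can fix a bridge mixture with $\Var Y=(1-o(1))\sigma^2$.

For each fixed $\delta>0$, the part of the environment with range larger than $\delta w$ is negligible:
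\begin{equation}\label{negl}
\sigma^{-2}\,n\Gamma^>_{\delta w}(0)\le C\delta^{-\theta}(n^\chi/\sigma)^{(4+\theta)/2}\longrightarrow0 .
\end{equation}

By Proposition \ref{Pexp}, Lemma \ref{Ldisp} applies with $p=q=4$ and $s=C\sigma$. It has two consequences, in which $e$ is any unit vector and $C$ is absolute. First, with $\hP$-probability at least $1-\delta$,
\begin{equation}\label{holder}
|(B_j-B_i)\cdot e|\le\frac C\delta\,w\Big(\frac{j-i}n\Big)^{1/8}\quad\text{for all }i<j .
\end{equation}
Second, let $\varphi_i=\frac in(1-\frac in)$, and define the \emph{bend} $\gamma(y)=yw\varphi\,e$. Then $|\gamma(y)|_*^2\le y^2\sigma$, and so
\begin{equation}\label{bend}
\|Y^{\gamma(y)}-Y\|_2\le Cy\sigma\quad\text{for }0\le y\le1 .
\end{equation}

\medskip\noindent\textbf{Case (i).}
We shall choose absolute constants $\eps,\delta,D,L$, in this order. We then choose $\theta_*$ so small that $L^{1-2\chi}\le5/4$ for $\theta<\theta_*$. Divide time into $L$ blocks and put $r=\lceil n/L\rceil$. By \eqref{record}, $L\sigma(r)^2\le\frac32\sigma^2$ for large $n$.

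\smallskip\noindent\emph{Step 1: single blocks carry much of the variance.}
Let $\Pi F=\sum_j(\E[F\mid\text{block }j]-\E F)$. This is an orthogonal projection. Write the orthogonal decomposition $\bY=\sum_{A\ne\emptyset}Y_A$ over sets $A$ of blocks, as in \cite{ES}. By (F2),
\[
\sum_A|A|\,\|Y_A\|_2^2=\sum_j\E\Var(Y\mid\text{layers outside block }j)\le L\sigma(r)^2 .
\]
The left side is at least $2\Var Y-\|\Pi Y\|_2^2$. Hence $\|\Pi Y\|_2^2\ge(\frac12-o(1))\sigma^2$.

Take $e=e_1$ and let $\widetilde Y=\int_0^1Y^{\gamma(\eps u)}du$. By \eqref{bend}, we can fix $\eps$ so that for large $n$,
\begin{equation}\label{first}
\|\Pi\widetilde Y\|_2^2\ge\sigma^2/3 .
\end{equation}

\smallskip\noindent\emph{Step 2: replicas sharing one block must often meet there.}
Let $g^0=g$. For $1\le j\le L$, let $g^j$ agree with $g$ on block $j$ and consist of fresh independent layers elsewhere. Let $U_0,\dots,U_L$ be uniform on $[0,1]$, independent of each other and of the environments.

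Let $Y^j$ be $Y^{\gamma(\eps U_j)}$ computed in $g^j$. Given all these variables, sample independent paths $X^j=S^j+\gamma(\eps U_j)$ from the corresponding Gibbs measures. Two facts will be used. The paths $X^1,\dots,X^L$ are i.i.d. Also, by (F5), $S^j$ has law $\hP$ and is independent of $U_j$.

Let $q_j$ be the probability that $|X^0_i-X^j_i|<\delta w$ for some $i$ in block $j$. Let $\mathcal O_j$ be generated by $U_0$, $U_j$ and the layers of $g^0$ and $g^j$ outside block $j$. By bilinearity,
\[
\Var\E[\widetilde Y\mid\text{block }j]=\E\Cov(Y^0,Y^j\mid\mathcal O_j).
\]
By (F2), Proposition \ref{Ptwo}(ii) applies on block $j$, with $R=\delta w$. Summing over $j$, and using Jensen's inequality and \eqref{negl}, we get
\[
\|\Pi\widetilde Y\|_2^2\le C\sigma^2\Big(\frac1L\sum_jq_j\Big)^{1/6}+o(\sigma^2).
\]
With \eqref{first}, this shows that for some absolute $c_1>0$ and large $n$,
\begin{equation}\label{often}
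\frac1L\sum_jq_j\ge c_1 .
\end{equation}

\smallskip\noindent\emph{Step 3: one path cannot meet many independent paths.}
Put $x^j=X^j\cdot e/w$. Call $x^j$ \emph{regular} if its deviation from its chord, as a function of $i/n$, is $\frac18$-H\"older with constant $M=C/\delta$. By \eqref{holder}, for a suitable $C$ this has probability at least $1-\delta$.

Choose $D$ with $M(2/D)^{1/8}\le\delta$. Take $L$ to be a multiple of $D$, and split the blocks into $D$ groups of $L/D$ consecutive blocks. Let $\mathcal F$ be the space of continuous functions which are affine on each group. It has dimension $D+1$. A regular $x^0$ is uniformly within $\delta$ of some $f\in\mathcal F$.

For $f\in\mathcal F$, let $h_j(f)$ be the indicator of the event that $x^j$ is regular and
\[
\min_{t\in\{t_{j-1},t_j\}}(x^j-f)(t)\le3\delta,\qquad \max_{t\in\{t_{j-1},t_j\}}(x^j-f)(t)\ge-3\delta .
\]
On block $j$, a regular $x^j$ is within $\delta$ of its linear interpolation. So if $x^0$ and $x^j$ are regular and come within $\delta$ of each other in block $j$, then $h_j(f)=1$ for the function $f$ that approximates $x^0$. Thus
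\begin{equation}\label{sup}
\sum_jq_j\le2\delta L+\E\sup_{f\in\mathcal F}\sum_jh_j(f).
\end{equation}

Given the paths, the vector $(h_j(f))_{j\le L}$ is determined by the signs of $4L$ affine functions of $f$. It therefore takes at most $(CL)^{D+1}$ values. Since $x^1,\dots,x^L$ are independent, the symmetrization argument of Vapnik and Chervonenkis \cite{VC} gives
\begin{equation}\label{vc}
\E\sup_{f}\sum_jh_j(f)\le\sup_f\sum_j\E h_j(f)+C\sqrt{DL\log L}.
\end{equation}

Now fix $f$. The paths have the same law, so we may compute $\sum_j\E h_j(f)$ with a single path $x=S\cdot e/w+\eps U\varphi$. On a given group, let $\lambda$ be the chord of $x$ minus $f$. This is an affine function, and there are two possibilities.
\begin{itemize}
\item The slope of $\lambda$ is at most $\delta/r$ in absolute value. Then $h_j(f)=1$ forces $|x-f|(t_j)\le5\delta$. Since $U$ is independent of $S$, this has probability at most $\min(1,10\delta/(\eps\varphi_{t_j}))$. The sum of these bounds over all $j$ is at most $CL\sqrt{\delta/\eps}+C$.
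\item The slope is larger. Then $h_j(f)=1$ forces $|\lambda|\le M+3\delta$ somewhere in $[t_{j-1},t_j]$. This happens for at most $CM/\delta$ blocks of the group.
\end{itemize}
Together with \eqref{sup} and \eqref{vc}, this gives
\[
\frac1L\sum_jq_j\le2\delta+C\sqrt{\frac\delta\eps}+\frac{CDM}{\delta L}+C\sqrt{\frac{D\log L}L}.
\]
For $\delta$ small and then $L$ large, this contradicts \eqref{often}.

\medskip\noindent\textbf{Case (ii).}
We shall choose $J,\eps,\delta,d_0$ in this order, depending only on $\chi_0$. Note that the inequality in \eqref{record} remains true with $\chi_0$ in place of $\chi$.

\smallskip\noindent\emph{Step 1: one coordinate of the path is almost straight.}
Fix $0<i<n$. There are allowed paths $\gamma^1,\dots,\gamma^d$, orthonormal for $[\cdot,\cdot]$, such that
\[
B_i=\sqrt{i(n-i)/n}\;\zeta,\qquad \zeta=([\gamma^a,S])_{a\le d}.
\]
For $z\in\R^d$ write $Y^z=Y^{\sum_az_a\gamma^a}$. By \eqref{jensen}, $Y^z\ge Y+z\cdot\av\zeta-|z|^2/2$. For $k>0$, we integrate $e^{kY^z}$ against the Gaussian law of covariance $k^{-1}\mathrm{Id}$. Since each $Y^z$ has the law of $Y$, we find
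\[
\E e^{k\bY}\ge2^{-d/2}\,\E\exp\big(k\bY+k|\av\zeta|^2/4\big)\ge2^{-d/2}\exp\big(k\,\E|\av\zeta|^2/4\big).
\]
Take $k=c_0/\sigma(\lceil n/d\rceil)$. By Proposition \ref{Pexp} with $d$ blocks, the left side is at most $e^{Cd}$. Hence $\E|\av\zeta|^2\le Cd\,\sigma(\lceil n/d\rceil)$.

Moreover, $\E\log\av{e^{z\cdot\zeta}}=|z|^2/2$ by \eqref{CM}. Taking second differences at $z=0$ and using Fatou's lemma gives $\E\av{|\zeta-\av\zeta|^2}\le d$. By \eqref{record},
\begin{equation}\label{kinetic}
\E\av{|B_i|^2}\le Cd^{1-\chi_0}w^2 ,
\end{equation}
with $C$ absolute.

Given $\delta$, take a grid of $D=D(\delta)$ equally spaced times. By \eqref{holder}, we can choose $D$ so that, for each unit vector $e$, the oscillation of $B\cdot e$ between grid times is at most $\delta w/2$ with probability at least $1-\delta/2$. By \eqref{kinetic}, some coordinate vector $e$ satisfies
\[
\sum_{i\in\text{grid}}\E\av{(B_i\cdot e)^2}\le CDd^{-\chi_0}w^2.
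\]
For this $e$, and for $d\ge d_0(\delta,\chi_0)$,
\begin{equation}\label{straight}
\hP\big(\max_i|B_i\cdot e|>\delta w\big)\le\delta .
\end{equation}

\smallskip\noindent\emph{Step 2: a small bend separates the polymer from itself.}
Divide time into $J$ blocks. Let $Y'=Y^{\gamma(\eps)}$, with the bend in the direction $e$. Let $A$ be the event that both replicas, before the bend is added, satisfy $\max_i|B_i\cdot e|\le\delta w$.

On $A$, the difference of the $e$-coordinates of the two paths, divided by $w$, is within $2\delta$ of a function $a+bt+\eps t^2$, where $t=i/n$. For all $a$ and $b$, the set $\{t:|a+bt+\eps t^2|\le3\delta\}$ consists of at most two intervals, each of length at most $2\sqrt{6\delta/\eps}$. We take $\delta$ so small that this length is below $1/(2J)$.

Then $A\subset\bigcup_ID_I$ with $R=\delta w$. Here $I$ ranges over at most $J^2$ sets, each made of two pairs of adjacent blocks.

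Put $\Lambda=c_0J^{\chi_0}/4$ and $k=\Lambda/\sigma$. By \eqref{record}, Proposition \ref{Ptwo}(i) applies for large $n$. Using \eqref{negl} and the subadditivity of $x\mapsto x^k$, we get
\[
\E\big[e^{k(\bY+\bY')}\av{\ind_A}_2^k\big]\le CJ^2\,(\E e^{k\bY})^2 .
\]
By Proposition \ref{Pexp} and \eqref{record}, $\E e^{8k|\bY|}$ is bounded by a constant that depends only on $J$ and $\chi_0$. So \eqref{bend} and \eqref{straight} show that the left side is at least $\E e^{2k\bY}-C(J,\chi_0)(\eps+\sqrt\delta)$. Since $\E e^{2k\bY}\ge1$, for $\eps$ and $\delta$ small enough we obtain
\begin{equation}\label{ratio}
\frac{\E e^{2kY}}{(\E e^{kY})^2}\le CJ^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: this ratio is exponentially large in $\Lambda$.}
Write $Y=\psi(G)$ in law, as in (F4), and let $\psi'$ be the right derivative of $\psi$. By convexity and Proposition \ref{Pexp}, for every $x_0$,
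\[
\Var Y\le\psi'(x_0)^2+C\sigma^2\,\PP(G>x_0)^{1/2}.
\]
So there is an absolute $x_0$ such that $\psi'\ge\sigma/2$ on $[x_0,\infty)$.

Let $\rho$ be the probability density proportional to $e^{k\psi(x)-x^2/2}$. Since $\psi$ is nondecreasing, $\rho$ gives mass at least $\PP(G>x_0)$ to $[x_0,\infty)$. Since $\psi$ is convex,
\[
\rho(x+u)+\rho(x-u)\ge2\rho(x)e^{-u^2/2},
\]
and integrating over $u$ shows that $\rho\le(2\pi)^{-1/2}$. Thus there is an absolute $c>0$ such that, with probability at least $c$, two independent samples $G_1,G_2$ from $\rho$ both exceed $x_0$ and differ by at least $c$.

The left side of \eqref{ratio} equals $\int e^{k\psi}\rho\cdot\int e^{-k\psi}\rho$, which is the mean of $\cosh(k\psi(G_1)-k\psi(G_2))$. It is therefore at least $c\cosh(c\Lambda/2)$. Since $\Lambda=c_0J^{\chi_0}/4$, this contradicts \eqref{ratio} for $J$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
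Proposition \ref{Pup} provides numbers $\theta_d$ with the stated properties such that $\sigma(n)\le Cn^\chi$ whenever $\theta<\theta_d$. The free walk is a bridge mixture, so the upper bound in (a) follows. Lemma \ref{Ldisp}(ii) then gives the upper bounds in (b).

For the lower bounds, take the free walk. Let $\nu$ be the uniform probability measure on the ball of radius $\ell=n^\xi$. Assumption \eqref{LR} implies $\Gamma(x)\asymp(1+|x|)^{-\theta}$. Since $\theta<d$, it follows that $(\Gamma*\nu)(x)\asymp(\ell+|x|)^{-\theta}$. Consider the Gaussian variable
\[
T=\sum_{n/2\le i\le n}\int g(i,x)\,\nu(dx).
\]
Its variance is at most $Cn\ell^{-\theta}=Cn^{2\chi}$.

For $z\ge0$, let $Y_z=Y^\gamma$ with $\gamma_i=\frac inze_1$. Integration by parts and (F5) give
\[
\Cov(Y_z,T)=\sum_{n/2\le i\le n}\E\big\langle(\Gamma*\nu)(S_i+\tfrac inze_1)\big\rangle .
\]
We already know that $\|S_i\|_2\le C\ell$. So $\Cov(Y_0,T)\ge cn^{2\chi}$ for some $c>0$. For the same reason, $\Cov(Y_z,T)\le\frac c2n^{2\chi}$ when $z=M\ell$ and $M$ is a large constant. By the Cauchy--Schwarz inequality,
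\[
\Var Y\ge c'n^{2\chi}\qquad\text{and}\qquad\|Y_{M\ell}-Y_0\|_2\ge c'n^\chi .
\]
The first inequality completes the proof of (a).

Finally, by \eqref{CM} and (F5), the derivative $\partial_zY_z$ has the law of $\av{S_n\cdot e_1}/n$ for every $z$. The second inequality therefore gives
\[
\big(\E|\av{S_n}|^2\big)^{1/2}\ge\frac{c'n^{1+\chi}}{M\ell}=\frac{c'}M\,n^\xi ,
\]
which completes the proof of (b).
\end{proof}

\end{document}
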